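\documentclass[11pt]{amsart}

\usepackage{amssymb,geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lm}[prop]{Lemma}
\newtheorem{teo}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{oss}[prop]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}

\title[Polynomial functionals with singular minimizers]{On the non-differentiability of minimizers\\ of strictly convex polynomial functionals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Degenerate elliptic equations; Hilbert's nineteenth problem; Singular minimizers; Finite projective planes}
\subjclass[2020]{35J70, 35B65, 49N60}

\begin{document}

\begin{abstract}
In every dimension $N\ge 12$, we construct a strictly convex polynomial $F$ such that $\int F(\nabla u)\,dx$ has a Lipschitz scalar minimizer which is not differentiable. The Hessian of $F$ is positive definite outside a set of thirteen points. Thus the question of De Silva and Savin on $C^1$ regularity has a negative answer even for analytic Lagrangians.
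\end{abstract}

\maketitle

\begin{center}
\begin{minipage}{11cm}
\small
\tableofcontents
\end{minipage}
\end{center}

\section{Introduction}

\subsection{The problem}
Let $F:\R^N\to\R$ be convex and of class $C^1$. We are concerned with scalar local minimizers of
\[
\mathfrak F(u,\Omega')=\int_{\Omega'}F(\nabla u)\,dx,
\]
that is, with weak solutions of
\begin{equation}\label{EL}
\operatorname{div}\nabla F(\nabla u)=0 .
\end{equation}
Lipschitz bounds are now available for very degenerate Lagrangians. A model result is that of Bousquet, Brasco, Leone and Verde \cite{BBLV}, which covers the {\it orthotropic} Lagrangian
\begin{equation}\label{ortho}
F(\xi)=\sum_{i=1}^N|\xi_i|^p,\qquad p\ge 2,
\end{equation}
in every dimension. The next step, which they raise as an open issue, is the continuity of the gradient.

Two extreme situations are well understood. If the graph of $F$ contains a segment, then Lipschitz minimizers need not be $C^1$. If $F$ is smooth and $D^2F>0$ everywhere, then they are smooth by the theorem of De Giorgi and Nash \cite{DG,Na}, and analytic when $F$ is. This is the solution of Hilbert's nineteenth problem.

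The Lagrangian \eqref{ortho} lies in between: it is $C^2$ and strictly convex, and even a polynomial when $p$ is an even integer, but its Hessian is not always invertible. One may hope that these qualitative properties alone force $C^1$ regularity. Indeed, De Silva and Savin \cite{DS} asked:
\begin{center}
{\it are Lipschitz minimizers of class $C^1$, whenever $F$ is strictly convex?}
\end{center}
Mooney \cite{Mo1} found a counterexample in $\R^4$. However, the Hessian of his Lagrangian is unbounded near a two-dimensional torus. His example therefore says nothing about smooth Lagrangians, for which ellipticity can only fail from below, as in \eqref{ortho}.

\subsection{Main result}
We show that the answer remains negative under the strongest possible smoothness assumption, and with only finitely many degenerate points.

\begin{teo}\label{teo:main}
Let $N\ge 12$. There exist a polynomial $F:\R^N\to\R$ and a set $V\subset \R^N$ of thirteen points, with the following properties:
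\begin{enumerate}
\item[(i)] $D^2F$ is positive definite on $\R^N\setminus V$, so that $F$ is strictly convex. The homogeneous part of $F$ of highest degree is a positive multiple of $|\xi|^p$, for an even integer $p$;
\item[(ii)] $\mathfrak F$ has a local minimizer in $\R^N$ which is Lipschitz and positively one-homogeneous, but not linear;
\item[(iii)] there is $\varphi\in C^\infty(\partial B_1)$ such that the minimizer of $\mathfrak F(\cdot,B_1)$ with boundary datum $\varphi$ is Lipschitz in $\overline{B_1}$ and not differentiable at the origin.
\end{enumerate}
The gradient of each of these two minimizers takes all the values in $V$, in every neighborhood of the origin.
\end{teo}

Hence Hilbert's condition $\det D^2F>0$ cannot be dropped even at finitely many points, for $F$ analytic and strictly convex. By (i), all local minimizers of our functional are locally Lipschitz, see \cite[Theorem 2.7]{FFM}. They need not have any further classical regularity.

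\begin{oss}[Comparison with previous results]
To our knowledge, no counterexample was known for a Lagrangian with locally bounded Hessian. We refer to \cite{Mo2} for a survey. On the positive side:
\begin{itemize}
\item in the plane, $C^1$ regularity holds for every strictly convex $F\in C^2$, see \cite[Theorem 1.1]{DS}. More general planar equations are treated in \cite{LL,LT}. For \eqref{ortho} in the plane, see \cite{BB} and the sharp result of \cite{Ka};
\item in every dimension, if $F$ is smooth and $D^2F>0$ outside a compact set $V$, then the gradient can only oscillate within the convex hull of $V$, see \cite{CF,Mo1};
\item minimizers are $C^1$ if moreover $V$ is finite and contained in a two-dimensional plane, see \cite{Mo1}. Theorem \ref{teo:main} shows that finiteness alone is not enough, however smooth $F$ is.
\end{itemize}
\end{oss}

\begin{oss}
We mention what the theorem does not decide.
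\begin{enumerate}
\item We do not know the least dimension in which a smooth counterexample exists. It lies between $3$ and $12$.
\item Our polynomial is not orthotropic. As for \eqref{ortho}, the theorem only shows that a proof of $C^1$ regularity in all dimensions must use more than smoothness and strict convexity.
\end{enumerate}
\end{oss}

\subsection{Technical novelties of the proof}
We do not solve \eqref{EL} explicitly. We build a one-homogeneous subsolution $\underline u$ and a one-homogeneous supersolution $\overline u\ge\underline u$, such that no linear function lies between them. A solution trapped between the two cannot be differentiable at the origin.

The starting point is the projective plane of order $3$, which has $13$ points and $13$ lines. We attach a linear function $x_i=\xi_i\cdot x$ to each point $i$. Since any two lines $P,Q$ meet, we have the classical bottleneck inequality (see \cite{EF})
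\begin{equation}\label{minimax}
\max_P\,\min_{i\in P}x_i\le \min_Q\,\max_{i\in Q}x_i .
\end{equation}
What matters here is that, for each point $b$, both sides are equal to $x_b$ near a whole {\it three-dimensional subspace} $E_b$, minus the origin. We obtain $\underline u$ by lowering the left-hand side of \eqref{minimax}, and $V$ is the set of the slopes $\xi_b$. There are two difficulties.

{\bf a)} The two barriers must touch along $E_b$, in spite of the smoothness of $F$. We arrange that $D^2F(\xi_b)$ has range $E_b$. With $x=z+y\in E_b\oplus E_b^\perp$, the function
\[
x_b-|y|^{3/2}\,|z|^{-1/2}
\]
is then the model subsolution, because $|z|^{-1/2}$ is superharmonic in $\R^3$. This is why we need a plane of order $3$, and thus $12$ variables. Profiles of this type appear, for a different purpose, in the unbounded minimizers of Giaquinta \cite{Gia} and Marcellini \cite{Ma}.

{\bf b)} The concave folds of $\min_{i\in P}x_i$ must be rounded off. We take $F$ almost affine on the simplex with vertices $\{\xi_i\}_{i\in P}$, and we bend the fold in a transversal direction in which $F$ is stiff. Near the vertex $\xi_b$, this direction has to belong to $E_b$, so it must change from one vertex to another. The change is made possible by a {\it separately} concave function, defined on a cone which is far from being convex (Lemma \ref{lm:sep}).

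All the resulting inequalities are stable under small perturbations of $F$ which vanish to sixth order on $V$. This allows us to replace $F$ by a polynomial.

The idea of looking for singular minimizers among one-homogeneous saddle functions with finitely many ``horns'' comes from \cite{Mo1}, in connection with the example of Martinez-Maure \cite{MM}. Piecewise linear saddle functions and their smoothing were used by Panina \cite{Pa} in convex geometry.

\subsection{Plan of the paper}
Section \ref{sec:prelim} contains the notation and three auxiliary results. Point {\bf b)} is carried out in Section \ref{sec:lines}. In Section \ref{sec:points} we deal with point {\bf a)} and obtain the subsolution, for a smooth Lagrangian. Theorem \ref{teo:main} is proved in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

We write $A:B=\operatorname{tr}(AB)$ for symmetric matrices. ``Homogeneous'' means positively one-homogeneous. We denote by $\phi$ a standard mollifier supported in the unit ball, and $\phi_s$ its rescaling to the ball of radius $s$.

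\subsection{Subsolutions}
A Lipschitz function $w$ is a {\it subsolution} of \eqref{EL} if $\int\nabla F(\nabla w)\cdot\nabla\eta\,dx\le0$ for every nonnegative test function $\eta$. In this case $-w(-x)$ is a supersolution. If $F$ is strictly convex, the usual comparison principle holds.

\begin{lm}\label{lm:max}
Let $F\in C^2(\R^N)$ be convex, let $w$ be Lipschitz on $\R^N$ and let $\Sigma$ be a finite union of subspaces of codimension at least $2$. Suppose that, near each point outside $\Sigma$, $w$ is the maximum of finitely many smooth functions $w_j$ with $D^2F(\nabla w_j):D^2w_j\ge 0$. Then $w$ is a subsolution in $\R^N$.
\end{lm}
\begin{proof}
The maximum of two subsolutions $w_1,w_2$ is a subsolution. To see this, test the two inequalities with $\eta\,\gamma_k(w_1-w_2)$ and $\eta\,(1-\gamma_k(w_1-w_2))$, where the $\gamma_k$ are smooth nondecreasing approximations of $1_{(0,\infty)}$, and use the monotonicity of $\nabla F$. By a partition of unity, $w$ is a subsolution outside $\Sigma$. Finally, $\nabla F(\nabla w)$ is bounded and $\Sigma$ can be cut off by functions whose gradients tend to $0$ in $L^1_{\rm loc}$.
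\end{proof}

\subsection{The projective plane}
We call {\it points} the elements of $\mathbb Z/13\mathbb Z$ and {\it lines} the translates of $\{0,1,3,9\}$. Each line has four points and each point lies on four lines. Two distinct lines meet in exactly one point, and two distinct points lie on exactly one line. Points are denoted by $a,b,i$ and lines by $P,Q$.

We identify $\R^{12}\subset\R^N$ with the hyperplane of vectors of $\R^{13}$ having zero sum. Let $\xi_i$ be the orthogonal projection of the $i$-th basis vector onto this hyperplane. Then $|\xi_i|<1$ and $|\xi_i-\xi_b|=\sqrt2$ for $i\ne b$. We set
\[
V=\{\xi_i\}_i,\qquad x_i=\xi_i\cdot x\quad (x\in\R^N),\qquad \sigma_P=\sum_{i\in P}\xi_i .
\]
From now on, subscripts on $x,y,\nu$ always have this meaning. We have $\sigma_P\cdot\xi_i=9/13$ if $i\in P$ and $\sigma_P\cdot\xi_i=-4/13$ otherwise. For a point $b$, we define the three-dimensional space
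\[
E_b=\Big\{z=\sum_{Q\ni b}z_Q\,\sigma_Q\ :\ \sum_{Q\ni b}z_Q=0\Big\}.
\]
If $z\in E_b$, then $\xi_b\cdot z=0$, and $\xi_i\cdot z=z_Q$ for $i\in Q\setminus\{b\}$. We also introduce the {\it margins}
\[
s_{b,Q}(x)=\min_{i\in Q\setminus\{b\}}(x_i-x_b)\quad (Q\ni b),\qquad S_b(x)=\max_{Q\ni b}s_{b,Q}(x).
\]
They are homogeneous and $2$-Lipschitz. For $x=z+y\in E_b\oplus E_b^\perp$ we have
\begin{equation}\label{margin}
s_{b,Q}(x)=z_Q+s_{b,Q}(y),\qquad S_b(x)\ge \frac{|z|}{6}-2\,|y| ,
\end{equation}
since $|z|^2=3\sum z_Q^2\le 36\,(\max z_Q)^2$. In particular, $S_b$ is convex in $z$.

Given $b\in P$, we number the other lines through $b$ as $P_1,P_2,P_3$ and set
\[
e_{b,P}=\sigma_{P_1}-\sigma_{P_2},\qquad f_{b,P}=\sigma_{P_2}-\sigma_{P_3},\qquad m_{b,P}=\sigma_P-\sigma_{P_3}.
\]
This is a basis of $E_b$, and
\begin{equation}\label{basis}
e_{b,P}\cdot\xi_i=f_{b,P}\cdot \xi_i=0\quad (i\in P),\qquad m_{b,P}\cdot\xi_b=0,\qquad m_{b,P}\cdot\xi_i=1\quad (i\in P\setminus\{b\}).
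\end{equation}

\subsection{Two auxiliary functions}

\begin{lm}[A separately concave function]\label{lm:sep}
Write $x=(s,s',y)\in\R\times\R\times\R^{N-2}$ and let $\mathcal K=\{x\ne0: \big||s|-|s'|\big|\le 2\,|y|\}$. There exists a positive homogeneous function $h\in C^\infty(\R^N\setminus\{0\})$ such that
\[
h\,h_{ss}+204\,h_s^2<0\qquad\text{and}\qquad h\,h_{s's'}+204\,h_{s'}^2<0\qquad\text{on }\mathcal K.
\]
\end{lm}
\begin{proof}
We need $h^{205}$ to have negative second derivatives in $s$ and in $s'$ on $\mathcal K$. It is enough to define $h$ near $\mathcal K$, and then to extend it. Let $w=|s\,s'|$, $T=40\,|y|^2$ and
\[
q=s^2+s'^2-2\,\sqrt{w^2+T^2},
\]
which is smooth near $\mathcal K$. On $\mathcal K$ we have $s'^2\le w+2\,|y|\,|s'|$, hence $s'^2\le 2\,w+T/10$. It follows that
\[
|q|\le 4\,|y|^2+2\,T\le C\,|y|^2,\qquad |q_s|\le 4\,|y|+\frac{2\,|s'|\,T}{\sqrt{w^2+T^2}}\le C\,|y|,
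\]
and
\[
q_{ss}=2-\frac{2\,s'^2\,T^2}{(w^2+T^2)^{3/2}}\ge 2-2\left(\frac{4}{3\sqrt3}+\frac1{10}\right)>\frac14 .
\]
We set $\rho=(s^2+s'^2+A^2\,|y|^2)^{1/2}$ and $h^{205}=\rho^{205}-\Lambda\,\rho^{203}\,q$. Since $|\rho_s|\le 1$, $0\le\rho_{ss}\le1/\rho$ and $|y|\le\rho/A$, for $A\ge1$ we get on $\mathcal K$
\[
h^{205}\ge\rho^{205}\Big(1-\frac{C\,\Lambda}{A^2}\Big),\qquad (h^{205})_{ss}\le\rho^{203}\Big(205^2-\Lambda\,\Big(\frac14-\frac CA\Big)\Big).
\]
We take $\Lambda=8\cdot206^2$ and then $A$ large. The variable $s'$ plays a symmetric role.
\end{proof}

For a function $G$ on $\R^3$ and $\eta\neq0$, we write $G_{rr}(\eta)=D^2G(\eta)\,\eta\cdot\eta/|\eta|^2$.

\begin{lm}[Rounding a cone]\label{lm:cone}
Let $H:\R^3\to\R$ be homogeneous, and suppose that $H-c_1\,|\cdot|$ is convex for some $c_1>0$. There are convex functions $G_\varepsilon\in C^\infty(\R^3)$, $\varepsilon>0$, and a constant $C$ such that $|G_\varepsilon-H|\le C\,\varepsilon$ and
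\begin{equation}\label{cone}
(G_\varepsilon)_{rr}\le \frac{C\,\varepsilon}{|\eta|^2},\qquad \Delta G_\varepsilon-\frac52\,(G_\varepsilon)_{rr}\ge \frac{c_1}{4\,(\varepsilon+|\eta|)} .
\end{equation}
Moreover, $G_\varepsilon\to H$ in $C^2$ near every point $\eta\neq 0$ around which $H$ is smooth.
\end{lm}
\begin{proof}
Let $H'=H-c_1\,|\cdot|$. The function $J(\eta,s)=H'*\phi_s(\eta)$ is jointly homogeneous and $|D^2J|\le C/s$. By homogeneity $|\eta|^2\,J_{rr}=s^2\,J_{ss}$, so that
\[
0\le J_{rr}(\eta,s)\le C\,\min\{1/s,\ s/|\eta|^2\}.
\]
For an integer $K$, we set $\varepsilon_k=2^{-k}\,\varepsilon$, $\gamma=(\varepsilon_K^2+|\eta|^2)^{1/2}$ and
\[
G_\varepsilon=c_1\,\gamma+\frac1K\sum_{k=1}^KJ(\cdot,\varepsilon_k).
\]
We have $\Delta\gamma-\frac52\,\gamma_{rr}=2/\gamma-\frac32\,\varepsilon_K^2/\gamma^3\ge1/(2\,\gamma)$. The second summand of $G_\varepsilon$ is convex and, by summing geometric series, its radial second derivative is at most $C/(K\,\gamma)$. Thus the second inequality in \eqref{cone} holds if $K$ is large, independently of $\varepsilon$. The other claims are immediate.
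\end{proof}

\section{Subsolutions attached to the lines}\label{sec:lines}

\subsection{Rounding the minimum}
On each line $P$ we choose once and for all a point $a=a(P)$. When the line is fixed, we write $e_b,f_b,m_b$ for $e_{b,P},f_{b,P},m_{b,P}$. For $0<d\le1$, we define the cone
\[
\mathcal R_P=\{x\ne0\ :\ S_b(x)\le d\,|x|\ \text{ for every }b\in P\}.
\]
Let $b\in P\setminus\{a\}$. The vectors $e_a$ and $e_b$ are orthogonal, and we write $x=s\,e_a+s'\,e_b+y$ with $y\perp e_a,e_b$. By looking at the two lines which define $e_a$, we find $S_a(x)\ge|s|-|s'|-2\,|y|$. In the same way, $S_b(x)\ge|s'|-|s|-2\,|y|$. Thus
\[
\big||s|-|s'|\big|\le2\,|y|+d\,|x|\qquad\text{on }\mathcal R_P .
\]
Let $h_b$ be the function of Lemma \ref{lm:sep} in these coordinates, and let $h_a=\sum_{b\in P\setminus\{a\}}h_b$. By compactness (and the Cauchy--Schwarz inequality for $h_a$), there are $d_0,c>0$ such that for $d\le d_0$
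\begin{equation}\label{concave}
-\partial^2_{\nu} h_i-204\,\frac{(\partial_\nu h_i)^2}{h_i}\ge c\qquad\text{on }\mathcal R_P\cap\partial B_1,\quad\text{for } i\in P,\ \nu\in\{e_a,e_i\}.
\end{equation}
{\it In this section, $c$ and $C$ denote positive constants which depend only on $N$ and on the functions $h_i$.} In particular, they are independent of $d$ and of the parameters $\kappa,\delta$ below.

Let $\theta(\lambda)=\lambda^{3/4}\,(1-\lambda)^{2/3}$ for $0\le\lambda\le1$. A direct computation gives
\begin{equation}\label{theta}
|\theta'|\le\frac{\theta}{\lambda\,(1-\lambda)},\qquad -\frac{\theta''}{\theta}=\frac{3}{16\,\lambda^2}+\frac2{9\,(1-\lambda)^2}+\frac1{\lambda\,(1-\lambda)}\ge\frac1{6\,\lambda^2\,(1-\lambda)^2}.
\end{equation}
For $0<\delta\le1$, we define
\begin{equation}\label{W}
W_P(x)=\min\Big\{\sum_{i\in P}\Big(\lambda_i\,x_i-\delta\,\theta(\lambda_i)\,h_i(x)\Big)\ :\ \lambda_i\ge0,\ \sum_{i\in P}\lambda_i=1\Big\}.
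\end{equation}
For $x\ne0$ the minimum point $\lambda=\lambda(x)$ is unique, and all its entries are positive since $\theta'(0^+)=+\infty$. By the implicit function theorem, $W_P$ is smooth outside the origin. It is clearly homogeneous.

\begin{lm}\label{lm:size}
There is $c_0>0$, independent of $\delta$, such that for $|x|=1$
\begin{equation}\label{size}
\min_{i\in P}x_i-C\,\delta\le W_P(x)\le\min_{i\in P}x_i-c_0\,\delta^3 .
\end{equation}
Moreover, if $b\in P$ and $s_{b,P}(x)\ge\alpha>0$, then $W_P(x)\ge x_b-C\,\delta^3/\alpha^2$.
\end{lm}
\begin{proof}
The first inequality is obvious. For the second, put the weight $1-t$ on a point where $x_i$ is minimal, and $t\le1/2$ on another point. This gives $W_P\le\min x_i+2\,t-c\,\delta\,t^{2/3}$, and we take for $t$ a small multiple of $\delta^3$. For the last claim, with $t=1-\lambda_b$ the sum in \eqref{W} is at least $x_b+\alpha\,t-C\,\delta\,t^{2/3}$.
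\end{proof}

\subsection{A nonsmooth Lagrangian}
For $b\in P$, let
\[
\Gamma_{b,P}(\xi)=\Big((m_b\cdot\xi)^2+(e_b\cdot\xi)^2+d^2\,(f_b\cdot\xi)^2\Big)^{1/2}-m_b\cdot\xi .
\]
This function is convex and nonnegative, and only depends on the projection of $\xi$ onto $E_b$. By \eqref{basis}, it vanishes on the convex hull of $\{\xi_i\}_{i\in P}$. We fix a numerical constant $\kappa_0>0$ such that $\kappa_0\sum_{b\in P}\Gamma_{b,P}\le1/2$ on $V$, for all $P$ and all $d\le 1$. For $0<\kappa\le1$ we set
\[
\kappa_{b,P}=\begin{cases}\kappa_0&\text{if }b=a(P),\\ \kappa_0\,\kappa&\text{otherwise},\end{cases}\qquad
F_P(\xi)=\sigma_P\cdot\xi+\sum_{b\in P}\kappa_{b,P}\,\Gamma_{b,P}(\xi),\qquad F_*=\max_PF_P .
\]
Observe that
\begin{equation}\label{values}
F_P(\xi_i)=\frac9{13}\quad\text{if }i\in P,\qquad F_P(\xi_i)\le\frac9{13}-\frac12\quad\text{if }i\notin P .
\end{equation}

\begin{prop}[Subsolutions along the lines]\label{prop:lines}
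One can fix $d\le d_0$, $\kappa$ and $c',r_*>0$ so that the following holds for every $\delta\le d$. Let $x\in\mathcal R_P\cap\partial B_1$, $\xi=\nabla W_P(x)$ and $t=1-\max_i\lambda_i(x)$. Then $|\xi|<2$ and:
\begin{enumerate}
\item[(a)] $\sigma_P\cdot\xi>F_Q(\xi)$ for $Q\ne P$, and the functions $\Gamma_{b,P}$, $b\in P$, are smooth near $\xi$. In particular $F_*=F_P$ is smooth near $\xi$;
\item[(b)] $D^2W_P(x)\ge-C\,(\delta\,t^{2/3}+\delta^{-1}\,t^{5/4})\,{\rm Id}$;
\item[(c)] $D^2F_*(\xi):D^2W_P(x)\ge c'\,\delta\,t^{-1/3}$;
\item[(d)] if $|\xi-\xi_b|\le r_*$ for some point $b$, then $b\in P$, $t\le C\,|\xi-\xi_b|$ and
\[
D^2\Gamma_{b,P}(\xi):D^2W_P(x)\ge c\,\delta\,t^{-1/3}.
\]
\end{enumerate}
\end{prop}
\begin{proof}
We drop the index $P$ from $W_P$ and $\Gamma_{b,P}$. We write $\theta_i=\theta(\lambda_i)$ and $t_i=1-\lambda_i\ge t$. All sums run over $i\in P$. Note that
\[
c\,t^{2/3}\le\sum\theta_i\le C\,t^{2/3}.
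\]
The proof has four steps.
\vskip.2cm\noindent
{\bf Step 1: position of the gradient.} By \eqref{W},
\[
\xi=\sum\lambda_i\,\xi_i-\zeta,\qquad\text{where}\quad\zeta=\delta\sum\theta_i\,\nabla h_i(x).
\]
We claim that
\begin{equation}\label{tilt}
|\zeta|\le C\,\delta\,t^{2/3}\le C\,d\,t .
\end{equation}
The first inequality is clear, and so is the second if $t\ge1/10$. Otherwise, let $b$ be the point with $t_b=t$. Then $\theta'(\lambda_b)\le-c\,t^{-1/3}$ and $\theta'(\lambda_i)\ge0$ for $i\ne b$. By minimality, $x_i-\delta\,\theta'(\lambda_i)\,h_i(x)$ does not depend on $i$. Thus $c\,\delta\,t^{-1/3}\le s_{b,P}(x)\le d$, which proves \eqref{tilt}.

By \eqref{basis} and \eqref{tilt}, for every $b\in P$
\begin{equation}\label{components}
m_b\cdot\xi=t_b+O(d\,t),\qquad e_b\cdot\xi=-e_b\cdot\zeta=O(d\,t),\qquad f_b\cdot\xi=O(d\,t).
\end{equation}
For $d$ small, we get $|\xi|<2$ and $m_b\cdot\xi\ge t_b/2>0$, so $\Gamma_b$ is smooth near $\xi$. A line $Q\ne P$ meets $P$ in only one point. Hence \eqref{values}, convexity and \eqref{tilt} give
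\[
\sigma_P\cdot\xi-F_Q(\xi)\ge\frac t2-C\,d\,t>0 .
\]
This is (a).
\vskip.2cm\noindent
{\bf Step 2: the Hessian of $W$.} Differentiating \eqref{W} twice in a direction $\nu$, we find
\[
\partial^2_\nu W=-\delta\sum\theta_i\,\partial_\nu^2h_i+\min_{\sum\omega_i=0}\ \sum\Big[2\,\omega_i\,\big(\nu_i-\delta\,\theta'(\lambda_i)\,\partial_\nu h_i\big)+\delta\,|\theta''(\lambda_i)|\,h_i\,\omega_i^2\Big].
\]
We may subtract any number $\alpha$ from all the $\nu_i$, and then drop the constraint on $\omega$. By \eqref{theta}, this yields
\begin{equation}\label{hessian}
\partial^2_\nu W\ge-\delta\sum\theta_i\Big(\partial_\nu^2h_i+12\,\frac{(\partial_\nu h_i)^2}{h_i}\Big)-\frac{12}\delta\sum\frac{\lambda_i^2\,t_i^2}{\theta_i\,h_i}\,(\nu_i-\alpha)^2 .
\end{equation}
Since $\lambda_i^2\,t_i^2/\theta_i=\lambda_i^{5/4}\,t_i^{4/3}\le t^{5/4}$, the choice $\alpha=0$ gives (b).
\vskip.2cm\noindent
{\bf Step 3: the contribution of each $\Gamma_b$.} Fix $b\in P$ and set $I_b=D^2\Gamma_b(\xi):D^2W(x)$. By homogeneity, the nonnegative matrix $D^2\Gamma_b(\xi)$ has range in the plane
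\[
Y=\{\nu\in E_b\ :\ \nu\cdot\xi=0\}.
\]
Each $\nu\in Y$ can be written as $\nu=\nu^0+\alpha\,m_b$, with $\nu^0$ in the span of $e_b,f_b$ and
\[
\alpha=\frac{\nu^0\cdot\zeta}{m_b\cdot\xi}.
\]
By \eqref{basis}, we have $\nu_b=0$ and $\nu_i=\alpha$ for $i\in P\setminus\{b\}$. With this $\alpha$, only the term $i=b$ survives in the last sum of \eqref{hessian}. Using $m_b\cdot\xi\ge t_b/2$, we get $\partial^2_\nu W\ge\mathcal B(\nu)$ on $Y$, where $\mathcal B$ is the quadratic form
\[
\mathcal B(\nu)=-\delta\sum\theta_i\Big(\partial_\nu^2h_i+12\,\frac{(\partial_\nu h_i)^2}{h_i}\Big)-\frac{48\,\lambda_b^2}{\delta\,\theta_b\,h_b}\,(\nu^0\cdot\zeta)^2 .
\]
As $\lambda_b^2\,t^{2/3}\le\theta_b$, we have $|\mathcal B(\nu)|\le C\,\delta\,t^{2/3}\,|\nu|^2$.

Let $\bar\nu\in Y$ be the vector with $\bar\nu^0=e_b$. By \eqref{components} we have $\bar\nu=e_b+O(d)$, and by differentiating $\Gamma_b$ twice
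\[
D^2\Gamma_b(\xi)=\frac1{t_b}\big(e_b\otimes e_b+O(d)\big)=\frac1{t_b}\big(\bar\nu\otimes\bar\nu+O(d)\big).
\]
Therefore $t_b\,I_b\ge\mathcal B(\bar\nu)-C\,d\,\delta\,t^{2/3}$. Writing $\partial$ for the derivative along $e_b$, we obtain
\begin{equation}\label{Ib}
\frac{t_b\,I_b}{\delta}\ge-\sum\theta_i\Big(\partial^2h_i+12\,\frac{(\partial h_i)^2}{h_i}\Big)-\frac{48\,\lambda_b^2}{\theta_b\,h_b}\Big(\sum\theta_i\,\partial h_i\Big)^2-C\,d\,t^{2/3}.
\end{equation}
In particular,
\begin{equation}\label{bad}
I_b\ge-C\,\delta\,t^{2/3}/t_b\qquad\text{for every }b\in P .
\end{equation}
There are two situations in which $I_b$ is positive.

The first is $b=a$. For every $i\in P$ we have $h_i\le h_a$ and $\lambda_a^2\,\theta_i\le\theta_a$. By the Cauchy--Schwarz inequality,
\[
\frac{\lambda_a^2}{\theta_a\,h_a}\Big(\sum\theta_i\,\partial h_i\Big)^2\le 4\sum\theta_i\,\frac{(\partial h_i)^2}{h_i}.
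\]
Since $12+4\cdot48=204$, we can apply \eqref{concave} with $\nu=e_a$ to all the terms of \eqref{Ib}. We get $t_a\,I_a/\delta\ge(c-C\,d)\,t^{2/3}$.

The second is $t_b\le t_*$, for a small $t_*<1/2$. Then $t_b=t$, $\theta_b\ge c\,t^{2/3}$ and $\theta_i\le t^{3/4}$ for $i\ne b$. Thus the terms involving some $i\ne b$ contribute $O(t^{3/4})$ to \eqref{Ib}. By \eqref{concave} with $i=b$ and $\nu=e_b$, we get $t_b\,I_b/\delta\ge(c-C\,t_*^{1/12}-C\,d)\,t^{2/3}$.

We now fix $t_*$ and $d$ small enough to have
\begin{equation}\label{good}
I_b\ge c\,\delta\,t^{2/3}/t_b\qquad\text{if }b=a\ \text{ or }\ t_b\le t_* .
\end{equation}
{\bf Step 4: conclusion.} By (a), the left-hand side of (c) is $\kappa_0\,(I_a+\kappa\sum_{b\ne a}I_b)$. By \eqref{bad}, the terms $\kappa\,I_b$ not covered by \eqref{good} add up to at least $-C\,\kappa\,\delta\,t^{2/3}/t_*$. We fix $\kappa$ so small that this is at least $-I_a/2$. If $t\le t_*$, then (c) follows from \eqref{good} for the point $b$ with $t_b=t$. If $t>t_*$, it follows from \eqref{good} for $b=a$.

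As for (d), if $b\notin P$ then $\sigma_P\cdot(\xi-\xi_b)=1+O(d)\ge1/2$, so $\xi$ is far from $\xi_b$. If $b\in P$, then $t_b\le2\,m_b\cdot(\xi-\xi_b)$. For $r_*$ small this forces $t=t_b\le t_*$, and \eqref{good} applies.
\end{proof}

\section{The subsolution for a smooth Lagrangian}\label{sec:points}

The parameters $d$ and $\kappa$ are now fixed, and constants may depend on them. They are still independent of $\delta$.

\subsection{Subsolutions attached to the points}
We fix a point $b$ and write $x=z+y\in E_b\oplus E_b^\perp$. For a small $\tau\le d/300$, we regularize the margin $S_b$ by setting
\[
\varrho(x)=\int S_b(x+\tau\,|y|\,\omega)\,\phi(\omega)\,d\omega+\tau\,|x| .
\]
This function is continuous and homogeneous, and $|\varrho-S_b|\le3\,\tau\,|x|$. Where $y\ne0$, it is smooth and $D^2_z\varrho>0$. We consider the closed cone
\[
\mathcal C_b=\{x\ :\ \varrho(x)\ge d\,|y|/2\}.
\]
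By \eqref{margin}, distinguishing whether $|z|\ge24\,|y|$ or not, we get
\begin{equation}\label{Cb}
S_b\ge\frac{d}{100}\,|x|\quad\text{on }\mathcal C_b,\qquad\qquad|x|\le C\,|y|\quad\text{on }\partial\mathcal C_b .
\end{equation}
We claim that $\tau$ can be fixed so that
\begin{equation}\label{nocrit}
\nabla_z\varrho(x)\ne0\qquad\text{if }x\in\mathcal C_b,\quad y\ne0\quad\text{and}\quad\min_{Q\ni b}s_{b,Q}(x)\le S_b(x)/2 .
\end{equation}
Indeed, by \eqref{margin} there is $z'\in E_b$, with $|z'|\le C\,|y|$, such that the four margins of $z'+y$ are all equal to the mean of the four margins of $x$. This mean is at most $\frac78\,S_b(x)$. By \eqref{Cb}, for $\tau$ small we have $\varrho(z'+y)<\varrho(x)$, and \eqref{nocrit} follows from the convexity of $\varrho$ in $z$.

Let $L_0$ be a large constant. We take $g\in C^\infty([d/2,\infty))$ with
\[
g'<0,\qquad \inf g>0,\qquad g(d/2)=L_0,\qquad g(3\,d/4)<c_0,
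\]
where $c_0$ is the constant in \eqref{size}. On $\mathcal C_b$, we define
\[
w_b^{1}=x_b-\delta^3\,|y|\,g\Big(\frac{\varrho}{|y|}\Big),\qquad w_b^{2}=x_b-\delta^3\,L_0\,\frac{|y|^{3/2}}{|z|^{1/2}},\qquad w_b=\max\{w_b^1,w_b^2\},
\]
with $w_b=x_b$ where $y=0$ and $w^2_b=-\infty$ where $z=0\neq y$. The function $w_b$ is continuous on $\mathcal C_b$.

At a point $x\ne0$ of $\partial\mathcal C_b$, \eqref{Cb} shows that $w_b\le x_b-c\,L_0\,\delta^3\,|x|$. By \eqref{Cb} and Lemma \ref{lm:size}, there is also a line $Q$ with $W_Q\ge x_b-C\,\delta^3\,|x|$. We can thus fix $L_0$, independently of $\delta$, so that
\begin{equation}\label{boundary}
w_b<\max_QW_Q\qquad\text{on }\partial\mathcal C_b\setminus\{0\}.
\end{equation}
Our candidate subsolution is the homogeneous function
\[
\underline u(x)=\max\Big\{\max_PW_P(x),\ \max_{b\,:\,x\in\mathcal C_b}w_b(x)\Big\}.
\]
It is continuous, by \eqref{boundary}. We say that one of the pieces $W_P,w_b^1,w_b^2$ is {\it active} at $x$ if it equals $\underline u$ there. Let $\Sigma=\bigcup_bE_b$.

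\begin{lm}[Active pieces]\label{lm:active}
Let $\delta$ be small, $|x|=1$ and $x\notin\Sigma$.
\begin{enumerate}
\item[(a)] If $W_P$ is active at $x$, then $x\in\mathcal R_P$.
\item[(b)] If $w_b^1$ is active at $x$, then $x$ belongs to a compact set $\mathcal A_b\subset\mathcal C_b\cap\partial B_1$, independent of $\delta$, on which $y\ne0$ and $\nabla_z\varrho\ne0$.
\item[(c)] If $w_b^2$ is active at $x$, then $|y|\le|z|$.
\end{enumerate}
In cases {\rm (b)} and {\rm (c)}, $x$ is an interior point of $\mathcal C_b$ and the gradient of the active piece is within distance $C\,\delta^3$ from $\xi_b$.
\end{lm}
\begin{proof}
If $S_b(x)\ge d$ for some $b\in P$, then $\varrho(x)\ge3\,d\,|y|/4$. Hence $x\in\mathcal C_b$ and, by \eqref{size}, $w_b(x)>x_b-c_0\,\delta^3\ge W_P(x)$. This proves (a).

If $w_b^1$ is active, then $w_b^1\ge w_b^2$ and $\inf g>0$ give $|z|\le C\,|y|$. Suppose that all four margins $s_{b,Q}(x)$ exceed $S_b(x)/2$. Then $x_i\ge x_b+d/200$ for all $i\ne b$, by \eqref{Cb}. For a line $P\not\ni b$ and $\delta$ small, \eqref{size} gives $W_P(x)>x_b\ge w_b(x)$, a contradiction. So (b) follows from \eqref{nocrit}.

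Finally, (c) follows from $w_b^2\ge w_b^1$ and $g\le L_0$. The last assertion follows from \eqref{boundary} and from the definition of the two pieces.
\end{proof}

Thus, near each point outside $\Sigma$, the function $\underline u$ is the maximum of finitely many smooth pieces, with gradients in $B_2$. In particular, $\underline u$ is Lipschitz.

\subsection{The smooth Lagrangian}
We set $\Phi(\xi)=F_*(\xi)+\delta^{5/2}\,|\xi|^2$. Its tangent cone at $\xi_b$ is
\[
T_b(\xi)=\max_{P\ni b}\Big(\sigma_P\cdot\xi+\kappa_{b,P}\,\Gamma_{b,P}(\xi)\Big)+\delta^{5/2}\,\big(2\,\xi_b\cdot\xi-|\xi_b|^2\big).
\]
More precisely,
\begin{equation}\label{tangent}
\Phi-T_b\ge\delta^{5/2}\,|\xi-\xi_b|^2\quad\text{in }\R^N,\qquad\qquad\Phi-T_b\le C\,|\xi-\xi_b|^2\quad\text{near }\xi_b,
\end{equation}
in a neighborhood independent of $\delta$. The first inequality holds because $\Gamma_{i,P}\ge0$. For the second, by \eqref{values} only the lines through $b$ matter near $\xi_b$. For such a line and $i\in P\setminus\{b\}$, the function $\Gamma_{i,P}\ge0$ is smooth near $\xi_b$ and vanishes at $\xi_b$.

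Let $\pi_b$ be the orthogonal projection onto $E_b$. The vectors $\sigma_P$ with $P\ni b$ differ by elements of $E_b$. Hence
\[
T_b(\xi)=H_b(\pi_b\,\xi)+\text{an affine function},
\]
where $H_b$ is independent of $\delta$ and is the maximum of four functions on $E_b$, each being the sum of a linear function and of a Euclidean norm. Such a norm remains convex after subtracting a small multiple of $|\cdot|$, as is seen by comparing Hessians. So Lemma \ref{lm:cone} applies to $H_b$. Let $T_{b,\varepsilon}$ be obtained from $T_b$ by replacing $H_b$ with the corresponding $G_\varepsilon$.

Let $\chi\in C^\infty(\R)$ be convex, with $\chi(s)=1$ for $s\le1/2$ and $\chi(s)=s$ for $s\ge3/2$. The regularized maximum
\[
\mathcal M(\alpha,\beta)=\beta+\delta^{11/2}\,\chi\Big(\frac{\alpha-\beta}{\delta^{11/2}}\Big)
\]
is smooth, convex and nondecreasing in each variable. We define
\[
\Psi_\varepsilon=\begin{cases}\mathcal M(\Phi*\phi_\varepsilon,\,T_{b,\varepsilon})&\text{in each ball }B_{1/2}(\xi_b),\\ \Phi*\phi_\varepsilon&\text{elsewhere},\end{cases}
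\]
and we define $\Psi_0$ in the same way, with $\Phi$ and $T_b$. By \eqref{tangent}, if $\delta$ is small and $\varepsilon$ is small depending on $\delta$, then
\begin{align}
\Psi_\varepsilon&=\Phi*\phi_\varepsilon&&\text{where }\dist(\xi,V)\ge2\,\delta^{3/2},\label{outer}\\
\Psi_\varepsilon&=T_{b,\varepsilon}+\delta^{11/2}&&\text{where }|\xi-\xi_b|\le\delta^{23/8}.\label{inner}
\end{align}
In particular, $\Psi_\varepsilon$ is smooth and convex on $\R^N$ for $\varepsilon>0$.

\begin{prop}[Stable subsolution]\label{prop:sub}
One can fix $\delta,\varepsilon,\mu>0$ with the following property: $\underline u$ is a subsolution of \eqref{EL} in $\R^N$ for every convex $F\in C^2(\R^N)$ such that
\begin{equation}\label{close}
|D^2F(\xi)-D^2\Psi_\varepsilon(\xi)|\le\mu\,\dist(\xi,V)^4\qquad\text{for }|\xi|\le2 .
\end{equation}
\end{prop}
\begin{proof}
By Lemma \ref{lm:max} and homogeneity, it is enough to show that $D^2F(\nabla w):D^2w>0$ at every $x\in\partial B_1\setminus\Sigma$, for each piece $w$ active at $x$. We choose $\delta$, $\varepsilon$ and $\mu$ in this order.
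\vskip.2cm\noindent
{\bf Step 1: the pieces $W_P$.} Let $x\in\mathcal R_P\cap\partial B_1$, and let $\xi,t$ be as in Proposition \ref{prop:lines}. We first consider $\Psi_0$.

If $\dist(\xi,V)>2\,\delta^{3/2}$, then $\Psi_0=\Phi$ near $\xi$. By parts (b) and (c) of that proposition,
\[
D^2\Psi_0(\xi):D^2W_P\ge c'\,\delta-C\,\delta^{5/2}\,(\delta+\delta^{-1})>0,
\]
for $\delta$ small.

Suppose now that $|\xi-\xi_b|\le2\,\delta^{3/2}$. By part (d), we have $b\in P$ and $t\le C\,\delta^{3/2}$. By part (a), the maxima which define $F_*$ and $T_b$ are attained only by $P$, near $\xi$. Thus, near $\xi$,
\[
\Psi_0=\kappa_{b,P}\,\Gamma_{b,P}+\delta^{11/2}\,\chi\Big(\frac{R}{\delta^{11/2}}\Big)+\text{an affine function},
\]
where
\[
R=\sum_{i\in P\setminus\{b\}}\kappa_{i,P}\,\Gamma_{i,P}+\delta^{5/2}\,|\cdot-\xi_b|^2 .
\]
In a fixed ball around $\xi_b$, the function $R$ is smooth, convex and nonnegative, with bounded Hessian, and $R(\xi_b)=0$. Hence $|\nabla R|^2\le C\,R$ near $\xi_b$. Since $\chi''$ is supported in $[1/2,3/2]$, the Hessian of $\delta^{11/2}\,\chi(R/\delta^{11/2})$ is nonnegative and bounded independently of $\delta$. By parts (b) and (d),
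\[
D^2\Psi_0(\xi):D^2W_P\ge\delta\,t^{-1/3}\,\Big(c-C\,t-C\,\delta^{-2}\,t^{19/12}\Big)\ge\delta\,t^{-1/3}\,\big(c-C\,\delta^{3/8}\big).
\]
We fix $\delta$ so small that this is positive, that all the previous requirements are met, and that the quantity $C\,\delta^3$ in Lemma \ref{lm:active} is less than $\delta^{23/8}$.

In both cases, the functions which enter into $\Psi_0$ are smooth near $\xi$, and in the second case $\pi_b\,\xi\ne0$. Hence $\Psi_\varepsilon\to\Psi_0$ in $C^2$ near the compact set $\nabla W_P(\mathcal R_P\cap\partial B_1)$. The strict inequality therefore persists for $\Psi_\varepsilon$, and then for $F$, if $\varepsilon$ and $\mu$ are small.
\vskip.2cm\noindent
{\bf Step 2: the pieces $w=w_b^1$.} Let $x\in\mathcal A_b$ and $\eta=\nabla_zw=\pi_b\nabla w$. We have
\[
\eta=\delta^3\,|g'|\,\nabla_z\varrho,\qquad D_z^2w=\delta^3\,\Big(|g'|\,D^2_z\varrho-\frac{g''}{|y|}\,\nabla_z\varrho\otimes\nabla_z\varrho\Big).
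\]
By compactness, $|\eta|$ is comparable to $\delta^3$ and
\[
D^2_zw\ge\delta^3\,\Big(c\,{\rm Id}-C\,\frac{\eta\otimes\eta}{|\eta|^2}\Big)\qquad\text{on }E_b.
\]
By \eqref{inner} and \eqref{cone},
\[
D^2\Psi_\varepsilon(\nabla w):D^2w=D^2G_\varepsilon(\eta):D^2_zw\ge\delta^3\,\Big(\frac{c}{\varepsilon+|\eta|}-\frac{C\,\varepsilon}{|\eta|^2}\Big).
\]
We fix $\varepsilon$ so small that this is positive on $\mathcal A_b$, and that Step 1 applies. The inequality persists for $F$, if $\mu$ is small.
\vskip.2cm\noindent
{\bf Step 3: the pieces $w=w_b^2$.} Here $r=|y|/|z|\in(0,1]$ and $|z|\ge1/2$. As $\delta$ and $\varepsilon$ are fixed, constants may now depend on them. With $\eta=\nabla_zw$, we compute
\[
\eta=\frac{\delta^3\,L_0}2\,r^{3/2}\,\frac z{|z|},\qquad D^2_zw=\frac{|\eta|}{|z|}\,\Big({\rm Id}-\frac52\,\frac{\eta\otimes\eta}{|\eta|^2}\Big).
\]
By \eqref{inner} and \eqref{cone},
\[
D^2\Psi_\varepsilon(\nabla w):D^2w=\frac{|\eta|}{|z|}\,\Big(\Delta G_\varepsilon(\eta)-\frac52\,(G_\varepsilon)_{rr}(\eta)\Big)\ge c\,r^{3/2}.
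\]
On the other hand, $|\nabla w-\xi_b|\le C\,r^{1/2}$ and $|D^2w|\le C\,r^{-1/2}$. Thus \eqref{close} gives
\[
D^2F(\nabla w):D^2w\ge c\,r^{3/2}-C\,\mu\,r^2\,r^{-1/2}>0,
\]
for $\mu$ small. The proof is complete.
\end{proof}

\section{Proof of Theorem \ref{teo:main}}\label{sec:proof}

\begin{proof}
Let $\delta,\varepsilon,\mu$ be given by Proposition \ref{prop:sub}. We abbreviate $D(\xi)=\dist(\xi,V)$.
\vskip.2cm\noindent
{\bf Step 1: the polynomial.} Let $\vartheta\in C_0^\infty(B_{1/2})$ be equal to $1$ on $B_{1/4}$, and set
\[
\widehat F(\xi)=\Psi_\varepsilon(\xi)+\mu'\sum_b\vartheta(\xi-\xi_b)\,|\xi-\xi_b|^6 .
\]
The function $\Psi_\varepsilon$ is convex and, by \eqref{outer}, $D^2\Psi_\varepsilon\ge2\,\delta^{5/2}\,{\rm Id}$ where $D\ge1/4$. For $\mu'>0$ small, $\widehat F$ satisfies \eqref{close} with $\mu/3$ in place of $\mu$, and there is $c_2\in(0,\mu)$ such that
\[
D^2\widehat F\ge c_2\,D^4\,{\rm Id}\qquad\text{on }\overline{B_5}.
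\]
We approximate $\widehat F$ in $C^6(\overline{B_5})$ by a polynomial. By Hermite interpolation, a further small correction makes its derivatives up to order five agree with those of $\widehat F$ on $V$. By Taylor's formula, we obtain a polynomial $\mathcal Q$ with
\[
|D^2\mathcal Q-D^2\widehat F|\le\frac{c_2}3\,D^4\qquad\text{on }\overline{B_5}.
\]
To restore convexity at infinity, we take
\[
F=\mathcal Q+\Pi_k,\qquad\Pi_k(\xi)=\Big(\frac{|\xi|}4\Big)^{2k}\,\prod_b|\xi-\xi_b|^6,
\]
with $k$ a large integer. On $\overline{B_2}$ we have $|D^2\Pi_k|\le C\,k^2\,4^{-k}\,D^4\le c_2\,D^4/3$. Hence $F$ satisfies \eqref{close}, and $D^2F>0$ on $\overline{B_2}\setminus V$.

For $|\xi|\ge2$, the logarithm of the product has first derivatives $O(|\xi|^{-1})$ and second derivatives $O(|\xi|^{-2})$. For a unit vector $\nu$ and $s=\nu\cdot\xi/|\xi|$, we deduce that
\[
\frac{|\xi|^2\,\partial_\nu^2\Pi_k}{\Pi_k}\ge2\,k\,(1-2\,s^2)-C+(2\,k\,|s|-C)_+^2\ge k,
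\]
if $k$ is large. So $D^2F>0$ for $2\le|\xi|\le5$. For $|\xi|\ge5$ and $k$ large, we have $k\,\Pi_k/|\xi|^2>|D^2\mathcal Q|$, and again $D^2F>0$. This proves (i), with $p=2\,k+78$.
\vskip.2cm\noindent
{\bf Step 2: the barriers.} By Proposition \ref{prop:sub}, $\underline u$ is a subsolution for $F$, so $\overline u(x)=-\underline u(-x)$ is a supersolution. By \eqref{Cb}, if $x\in\mathcal C_b$ then $x_b=\min_{i\in P}x_i$ for some line $P$. Together with \eqref{size} and \eqref{minimax}, this gives
\begin{equation}\label{order}
\underline u\le\max_P\,\min_{i\in P}x_i\le\min_Q\,\max_{i\in Q}x_i\le\overline u,
\end{equation}
and the first inequality is strict outside $\Sigma$.

By \eqref{margin}, near $E_b\setminus\{0\}$ both $x$ and $-x$ lie in $\mathcal C_b$. There the two middle terms of \eqref{order} are equal to $x_b$, and
\[
x_b-C\,\frac{|y|^{3/2}}{|z|^{1/2}}\le\underline u\le x_b\le\overline u\le x_b+C\,\frac{|y|^{3/2}}{|z|^{1/2}} .
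\]
Consequently, any function $u$ with $\underline u\le u\le\overline u$ in $B_1$ is differentiable at the points of $(E_b\setminus\{0\})\cap B_1$, with gradient $\xi_b$. This holds for every $b$, so $u$ is not linear. Nor is $u$ differentiable at the origin: by homogeneity, its differential would be a linear function lying between the barriers.
\vskip.2cm\noindent
{\bf Step 3: proof of (iii).} Near each point of $\partial B_1$ there is a smooth function between $\underline u$ and $\overline u$: we take $x_b$ near $E_b$, and a constant elsewhere. A partition of unity gives $\varphi\in C^\infty(\partial B_1)$ with $\underline u\le\varphi\le\overline u$. This datum satisfies the bounded slope condition, so the corresponding minimizer is Lipschitz, see \cite[Chapter 1]{Gi}. By comparison it lies between the barriers, and Step 2 applies.
\vskip.2cm\noindent
{\bf Step 4: proof of (ii).} Let $u_R$ be the minimizer of $\mathfrak F(\cdot,B_R)$ in $\underline u+W^{1,p}_0(B_R)$. By comparison, $\underline u\le u_R\le\overline u$, and $u_R\le u_{R'}$ in $B_R$ if $R\le R'$. By uniqueness, $u_{sR}(s\,x)=s\,u_R(x)$ for $s>0$. Thus $u=\lim_{R\to\infty}u_R$ is homogeneous and lies between the barriers. By the Caccioppoli inequality the convergence also holds weakly in $W^{1,p}_{\rm loc}$, and the limit $u$ is a local minimizer in $\R^N$.

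Finally, let $L$ be the Lipschitz constant of $\underline u$. For $v\in\R^N$, the function $u(\cdot+v)+L\,|v|$ is a solution which lies above $\underline u$. It therefore lies above each $u_R$, and above $u$. So $u$ is Lipschitz, and we conclude by Step 2.
\end{proof}

\begin{oss}[Quadratic growth]
The Lagrangian $\widehat F$ of Step 1 is smooth and has bounded Hessian. It is uniformly convex at infinity, and $D^2\widehat F>0$ outside $V$. Steps 2--4 apply to it with $p=2$. Thus in the theorem of De Giorgi and Nash, under the assumption $0\le D^2F\le C\,{\rm Id}$, the lower ellipticity bound cannot be allowed to vanish at thirteen points.
\end{oss}

\end{document}
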